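\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage,hyperref}
\usepackage[all]{xy}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\FF}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cpt}{\mathbb K}
\newcommand{\CP}{\mathbb{CP}^\infty}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Sp}{\mathtt{Sp}}
\newcommand{\iNS}{\mathtt{N}\mathcal{S}_*}
\newcommand{\pNSp}{\mathtt{NSp'}}
\newcommand{\SHo}{\mathtt{\Sigma Ho^{C^*}}}
\newcommand{\NSH}{\mathtt{NSH}}
\newcommand{\SW}{\mathtt{SW}}
\newcommand{\KKcat}{\mathtt{KK}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\K}{\mathrm{K}}
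\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\colim}{colim}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Thick ideals and nilpotence for finite noncommutative spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L85, 55P42, 55P60, 18G80, 19K35}
\keywords{noncommutative spectra, thick subcategory theorem, nilpotence theorem, Balmer spectrum, twisted $\K$-theory, bootstrap categories, K\"unneth formula}

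\begin{abstract}
We prove a thick subcategory theorem and a nilpotence theorem for the category $\cF$ of finite noncommutative spectra, which is generated by the matrix algebras inside the stable homotopy category of $C^*$-algebras. We determine all prime tensor ideals of $\cF$ and the topology of its Balmer spectrum, and hence all radical tensor ideals. A prime comes either from connective $\K$-theory or from a Morava $\K$-theory of the spaces of irreducible representations whose dimensions involve a given set of prime numbers. At chromatic height one, and only there, twisting by multiples of the Dixmier--Douady class yields infinitely many further primes. Each prime is the kernel of a theory with a K\"unneth isomorphism, and these theories detect tensor nilpotence. Finally we show that the Kasparov category of all separable $C^*$-algebras carries no theory with a K\"unneth isomorphism, for either the maximal or the minimal tensor product.
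\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\newpage
\begin{center}
{\bf Introduction}
\end{center}

The global structure of finite spectra is governed by two theorems of Devinatz, Hopkins and Smith \cite{DHS,HS}. The Morava $\K$-theories decide whether one finite spectrum can be built from another, and they decide whether a map is smash nilpotent. In \cite{Mah} Mahanta placed the stable homotopy theory of separable $C^*$-algebras inside a symmetric monoidal stable $\infty$-category $\pNSp$ and began to study its global structure through colocalizations. He raised the problem of comparing the bootstrap categories, or the thick subcategories, generated by two $C^*$-algebras (see Remarks 4.6 and 4.7 of \cite{Mah}). The role of the finite spectra is played here by the objects that are built in finitely many steps from the matrix algebras $M_n$. They form a tensor triangulated category $\cF$, which contains the noncommutative CW complexes of \cite{ELP}. In this article we prove the thick subcategory theorem, in the form of a classification of radical tensor ideals, and the nilpotence theorem for $\cF$.

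The closest earlier work is that of Arone--Barnea--Schlank \cite{ABS1,ABS2}. They described noncommutative CW-spectra as spectral presheaves on the matrix algebras, analysed the mapping spectra by a rank filtration, and gave a model for the rational category. They also mentioned the prospect of a noncommutative chromatic homotopy theory, without pursuing it. To our knowledge tensor ideals were understood only at two extremes. The subcategory generated by $\CC$ is the subject of \cite{HS}. Forcing matrix stability leads to modules over connective $\K$-theory \cite{Seg,DN,Thom}, to which \cite{DS} applies. The category $\cF$ itself is neither rigid nor generated by its unit.

Our answer is as follows. An object $A\in\cF$ has finitely many nonzero layers $\gr_nA$. One should think of $\gr_nA$ as the space of $n$-dimensional irreducible representations of $A$, together with its bundle of matrix algebras. Let $\Omega$ be the set of symbols
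$$\QQ,\qquad (p,1,j)\quad(0\le j\le\infty),\qquad (p,h)\quad(2\le h\le\infty),$$
where $p$ is a prime number. They stand for rational homology, for mod $p$ $\K$-homology twisted by $p^j$ times the Dixmier--Douady class, and for the Morava $\K$-theory $K(h)$. Let $\sigma(\gr_nA)\subseteq\Omega$ be the set of theories that do not vanish on the $n$-th layer, and let $k_*(A)$ be the connective $\K$-theory of $A$, which is a $\ZZ[u]$-module. We prove that {\em some tensor power of $B$ lies in the thick tensor ideal generated by $A$ if and only if}
\begin{equation}\label{criterion}
\Supp k_*(B)\subseteq\Supp k_*(A)\quad\text{and}\quad
\sigma(\gr_nB)\subseteq\bigcup_{m\mid n^\infty}\sigma(\gr_mA)\ \text{ for all } n.
\end{equation}
Here $m\mid n^\infty$ means that $m$ divides a power of $n$. The primes of $\cF$ are those coming from $\ZZ[u]$ and a family $\cP(S,\kappa)$, indexed by a set $S$ of prime numbers and a symbol $\kappa\in\Omega$ (see Theorem \ref{main}). In particular, there are continuum many. We also find all inclusions between them (see Theorem \ref{order}). For a fixed $S$ and $p\in S$ the familiar chromatic chain is replaced by the following diagram of strict inclusions:
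$$\xymatrix@R=1.2pc@C=1.3pc{
&&&(p,1,0)\ar[rd]\\
(p,\infty)\ar[r]&\cdots\ar[r]&(p,2)\ar[ru]\ar[r]\ar[rd]&(p,1,1)\ar[r]\ar@{.}[d]&\QQ.\\
&&&(p,1,\infty)\ar[ru]
}$$

In Section \ref{finite} we introduce the layers and prove the estimate that separates them. The connectivity of a corner embedding grows with the size of the matrices. Under tensor powers this size grows exponentially, whereas the dimensions of cells grow linearly. As a result a prime either comes from connective $\K$-theory or is determined by the layers (see Corollary \ref{layers}).

In Section \ref{homogeneous} we treat a single layer, which is a finite free $PU(n)$-spectrum. We show that, after tensoring with a large matrix algebra, the set $\sigma$ determines the thick subcategory that such an object generates (see Theorem \ref{homog}). This settles Mahanta's problem for homogeneous algebras over finite complexes up to such an amplification. The primes are classified in Section \ref{primes}. In Section \ref{nilp} we deduce the nilpotence theorem (see Theorem \ref{nilpotence}) and a noncommutative version of Nishida's theorem. The classical nilpotence theorem is an input to our proofs.

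In Section \ref{kasparov} we show that nothing of this kind can hold in the Kasparov category $\KKcat$ of all separable $C^*$-algebras. Skandalis \cite{Ska} used property (T) to show that $\K$-theory fails the K\"unneth formula. Starting from his example we prove that {\em no} homology theory on $\KKcat$ satisfies it (see Theorem \ref{nokunneth}), and that $\CC$ is a direct summand of the tensor square of an algebra with trivial $\K$-theory. These algebras are not nuclear, so the UCT problem for nuclear $C^*$-algebras is unaffected.

\medskip
\noindent
{\bf Notations and conventions:} All $C^*$-algebras, apart from $B(H)$ and the Calkin algebra, are separable. Until Section \ref{kasparov} their tensor product is the maximal one. Morphisms point in the direction of $*$-homomorphisms. We write $\Sigma$ for the shift of a stable $\infty$-category, so that the $C^*$-algebraic suspension is $\Sigma^{-1}$, and $\map$ for mapping spectra. We also use the following:
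\begin{enumerate}
\item $\thick(X)$ and $\Loc(X)$ are the thick and the localizing subcategory generated by $X$.
\item An {\em ideal} is a thick tensor ideal, and $\langle A\rangle$ is the ideal generated by $A$. A proper ideal $\cP$ is {\em prime} if $A\otimes B\in\cP$ implies $A\in\cP$ or $B\in\cP$. The primes form the Balmer spectrum $\Spc$. A tensor power of $B$ lies in $\langle A\rangle$ if and only if every prime containing $A$ contains $B$ [Lemma 4.2 of \cite{Bal}].
\item $\Sp^Y$ is the $\infty$-category of local systems of spectra on a space $Y$, and $\Sph[G]=\Sigma^\infty G_+$.
\item $K(h)$ is Morava $\K$-theory at a prime $p$, with $K(\infty)=H\FF_p$. Recall that $KU/p$ is a sum of shifts of $K(1)$.
\item $\Pi$ is the set of prime numbers and $\nu_p$ is the $p$-adic valuation. For $S\subseteq\Pi$ we let $\NN_S$ be the set of positive integers all of whose prime factors lie in $S$. It always contains $1$.
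\end{enumerate}

\section{Finite noncommutative spectra}\label{finite}
The Spanier--Whitehead category $\SW$ of $C^*$-algebras has morphism groups
$$\SW(A,B)=\colim_j\,[C_0(\RR^j,A),C_0(\RR^j,B)].$$
It is a full tensor triangulated subcategory of the homotopy category of the symmetric monoidal stable $\infty$-category $\Sp(\iNS)^\op$ (see Proposition 1.1 and the proof of Proposition 1.8 of \cite{Mah}).

\begin{defn}
The category $\cF$ of {\em finite noncommutative spectra} is the thick subcategory of $\Sp(\iNS)^\op$ generated by the algebras $M_n$, $n\ge1$. It is idempotent complete and closed under tensor products, and its unit is $\CC=M_1$.
\end{defn}

Let $X^j_{k,l}$ be the pointed space of $*$-homomorphisms $C_0(\RR^j,M_k)\to M_l$. Then
\begin{equation}\label{mapping}
\map(M_k,M_l)\simeq\colim_j\Sigma^{-j}\Sigma^\infty X^j_{k,l}
\end{equation}
(see Section 2 of \cite{ABS2}). The space $X^j_{k,l}$ is a point if $k>l$, and $X^j_{n,n}=S^j\wedge PU(n)_+$. Hence, as noted in \cite{ABS2},
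\begin{equation}\label{directed}
\map(M_k,M_l)=0\ \text{ for }k>l,\qquad \map(M_n,M_n)\simeq\Sph[PU(n)].
\end{equation}

\begin{lem}\label{connectivity}
The cofiber of the map $\map(M_k,M_l)\to\map(M_k,M_{l+1})$ induced by the corner embedding has no homotopy in degrees less than $(l+1)/k-1$.
\end{lem}

\begin{proof}
Fix $j\ge1$. The algebra $C_0(\RR^j,M_k)$ is generated by finitely many polynomial functions on $S^j$. Evaluation on these embeds $X^j_{k,l}$ in a Euclidean space. It is the image under a polynomial map of the product of $(S^j)^{r}$ with the space of isometries $\CC^{kr}\to\CC^l$, where $r=\lfloor l/k\rfloor$. Thus $(X^j_{k,l+1},X^j_{k,l})$ is a compact semialgebraic pair and can be triangulated.

Say that a locally compact space has {\em depth $\ge d$} if its compactly supported cohomology with coefficients in any field vanishes in degrees less than $d$. By the Leray spectral sequence, the source of a continuous map has depth $\ge d$ if all its fibers do. Taking the product with $\RR$ raises the depth by one. By \eqref{mapping} and the Hurewicz theorem it suffices to show that $Z=X^j_{k,l+1}\setminus X^j_{k,l}$ has depth $\ge j-1+(l+1)/k$.

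For $m\ge1$ let $Y_m$ be the space of commuting $j$-tuples of Hermitian $m\times m$ matrices. Then $Y_m=\RR^{j-1}\times Y'_m$, where in $Y_m'$ the first $j-1$ matrices are traceless. Project $Y'_m$ to these $j-1$ matrices. Each fiber is the Hermitian part of their commutant, a real vector space of dimension at least $m$. So $Y_m$ has depth $\ge j-1+m$. Let $N_m$ be the space of nondegenerate representations of $C_0(\RR^j,M_k)$ on $\CC^{km}$. It maps to the space of unital homomorphisms $M_k\to M_{km}$ with fibers $Y_m$, so it also has depth $\ge j-1+m$.

Now stratify $Z$ by the dimension $km$ of the essential subspace $W\subseteq\CC^{l+1}$ of a representation. The stratum $Z_m$ is a bundle with fiber $N_m$ over the space of $km$-planes $W\not\subseteq\CC^l$. The planes with a given intersection $W\cap\CC^l$ form an affine space $\CC^{l+1-km}$. Hence $Z_m$ maps to a Grassmannian with fibers $\CC^{l+1-km}\times N_m$, and its depth is at least
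$$j-1+m+2(l+1-km)\ \ge\ j-1+(l+1)/k.$$
The long exact sequences of the stratification give the same bound for $Z$.
\end{proof}

The next result identifies $\cF^\op$ with the compact objects among the noncommutative stable cell complexes of Example 1.18 of \cite{Mah}. It is not used in later proofs.

\begin{prop}
The symmetric monoidal functor $\cF\to(\pNSp)^\op$ is fully faithful.
\end{prop}

\begin{proof}
By Proposition 1.8 of \cite{Mah}, morphisms between $C^*$-algebras in the target are computed in $\SHo$, the Verdier quotient of $\SW$ that enforces excision for semisplit extensions. This category maps to the category $\NSH$ of stable asymptotic homotopy classes \cite{Thom}. Let $A$ and $B$ be suspensions of matrix algebras and consider
$$\SW(A,B)\to\SHo(A,B)\to\NSH(A,B).$$
The composite is bijective, by the argument that Dadarlat \cite{Dad} used for commutative algebras. Indeed, on generators an asymptotic morphism from $C_0(\RR^j,M_k)$ to $C_0(Y,M_l)$ approaches the polyhedron $X^j_{k,l}$ uniformly on $Y$, and a neighbourhood retraction turns it into a path of $*$-homomorphisms. The same applies to homotopies.

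It remains to see that the second map is injective. An asymptotic morphism from a nuclear algebra $A'$ to any $B'$ gives an extension $0\to C_0([1,\infty),B')\to E\to A'\to0$ and an evaluation map $E\to B'$. The extension is semisplit and its kernel is contractible, so $A'\leftarrow E\to B'$ is a morphism in $\SHo$. This defines a natural transformation $\NSH(A,-)\to\SHo(A,-)$ that preserves $\id_A$. By the Yoneda lemma it is a left inverse of the second map.
\end{proof}

\subsection{The layers of a finite noncommutative spectrum}
Let $\cF_n$, $\cF_{\le n}$ and $\cF_{\ge n}$ be the thick subcategories generated by the $M_k$ with $k=n$, $k\le n$ and $k\ge n$ respectively. By \eqref{directed} all morphisms from $\cF_{\ge n+1}$ to $\cF_{\le n}$ vanish. The objects $A$ that fit into a cofiber sequence
$$A_{\ge n+1}\to A\to A_{\le n},\qquad A_{\ge n+1}\in\cF_{\ge n+1},\quad A_{\le n}\in\cF_{\le n},$$
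therefore form a thick subcategory, which must be all of $\cF$, and the sequence is functorial. We call the cofiber $\gr_nA\in\cF_n$ of $A_{\ge n+1}\to A_{\ge n}$ the {\em $n$-th layer} of $A$. The functors $\gr_n$ are exact, and $A$ is an iterated extension of its finitely many nonzero layers.

\begin{lem}\label{grtensor}
There are natural equivalences $\bigoplus_{ab=n}\gr_aA\otimes\gr_bB\simeq\gr_n(A\otimes B)$, compatible with associativity and symmetry.
\end{lem}

\begin{proof}
If $ab=n$, the fiber of $A_{\ge a}\otimes B_{\ge b}\to\gr_aA\otimes\gr_bB$ lies in $\cF_{\ge n+1}$. We obtain a map
$$\gr_aA\otimes\gr_bB\simeq\gr_n(A_{\ge a}\otimes B_{\ge b})\to\gr_n(A\otimes B).$$
The sum of these maps is a natural transformation between functors that are exact in each variable, and it has the stated compatibilities by construction. It is an equivalence for matrix algebras, hence always.
\end{proof}

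\subsection{The cone of the corner embedding}
Let $C\in\cF$ be the cofiber of the corner embedding $\iota:\CC\to M_2$. Its layers are $\gr_1C=\Sigma\CC$ and $\gr_2C=M_2$. The object $M_l\otimes C$ is the cofiber of the corner embedding $M_l\to M_{2l}$. We sort the primes of $\cF$ according to whether they contain $C$.

\begin{prop}\label{separation}
Let $A\in\cF_{\le a}$ and $B\in\cF_{\ge b}$ with $a<b$. For all large $N$, every morphism $A^{\otimes N}\otimes C\to B^{\otimes N}\otimes C$ is zero.
\end{prop}

\begin{proof}
Choose $c$ such that $A$ and $B$ are retracts of iterated extensions of objects $\Sigma^iM_k$ with $|i|\le c$, and with $k\le a$ and $k\ge b$ respectively. Then $A^{\otimes N}\otimes C$ is a retract of an iterated extension of objects $\Sigma^iM_k$ with $|i|\le cN+1$ and $k\le2a^N$. Likewise $B^{\otimes N}\otimes C$ is obtained from objects $\Sigma^{i'}M_l\otimes C$ with $|i'|\le cN$ and $l\ge b^N$. By Lemma \ref{connectivity} the group $\pi_{i-i'}\map(M_k,M_l\otimes C)$ vanishes if $i-i'<l/k-1$. So it suffices that $2cN+1<\frac12(b/a)^N-1$.
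\end{proof}

\begin{cor}\label{layers}
Let $\cP$ be a prime of $\cF$ with $C\notin\cP$. Then $A\in\cP$ if and only if $\gr_nA\in\cP$ for all $n$.
\end{cor}

\begin{proof}
If the layers lie in $\cP$, then so does $A$. Conversely let $A\in\cP$. The boundary map $\partial:A_{\le n}\to\Sigma A_{\ge n+1}$ is then invertible in $\cF/\cP$, and so is $\partial^{\otimes N}\otimes C$. For large $N$ the latter map is zero by Proposition \ref{separation}. Thus $A_{\le n}^{\otimes N}\otimes C\in\cP$, whence $A_{\le n}\in\cP$. This holds for every $n$, so all layers lie in $\cP$.
\end{proof}

The quotient $\cF/\langle C\rangle$ is the connective theory of \cite{DN,Thom}. We let $k_*(A)$ be the graded group of morphisms from $\CC$ to $A$ in this quotient.

\begin{prop}\label{connective}
The category $\cF/\langle C\rangle$ is generated by its unit, and $k_*(\CC)=\ZZ[u]$ with $|u|=2$. The primes of $\cF$ containing $C$ are the ideals
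$$\cQ(\fp)=\{A\in\cF\mid k_*(A)_\fp=0\},$$
where $\fp$ runs through the homogeneous primes $(0)$, $(u)$, $(p)$, $(p,u)$ of $\ZZ[u]$. Moreover, $\cQ(\fp)\subseteq\cQ(\fp')$ if and only if $\fp'\subseteq\fp$.
\end{prop}

\begin{proof}
The corner embeddings $M_l\to M_{2l}$ are invertible in the quotient. By the two-out-of-six property for $M_l\to M_{l+1}\to M_{2l}\to M_{2l+2}$, so are all corner embeddings. Hence the unit generates.

The functor $\Phi(A)=\colim_l\pi_*\map(A,M_l)$ inverts $M_k\otimes\iota$. An inverse is given by $\phi\mapsto\phi\otimes M_2$, because the maps $\iota\otimes M_2$ and $M_2\otimes\iota$ from $M_2$ to $M_4$ are homotopic. So $\Phi$ descends to the quotient. There it is represented by $\CC$: the Yoneda map given by $\id_\CC$ is inverse to the map that composes $\phi:A\to M_l$ with the inverse of $\CC\to M_l$. By Segal's theorem \cite{Seg}, $\Phi(\CC)$ is the coefficient ring $\ZZ[u]$ of connective $\K$-theory (see also \cite{DN,ABS2}).

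Now apply Theorem 1.1 and Corollary 1.2 of \cite{DS}. They state that if a tensor triangulated category is generated by its unit, and the graded endomorphism ring of the unit is even, noetherian and regular, then its Balmer spectrum is the homogeneous spectrum of that ring and supports are module supports.
\end{proof}

\section{Homogeneous noncommutative spectra}\label{homogeneous}
The matrix algebras and their isomorphisms form a symmetric monoidal $\infty$-groupoid $\mathcal B=\coprod_nBPU(n)$. An object $A\in\cF_n$ defines a local system $X_A=\map(A,-)$ on $BPU(n)$. By \eqref{directed}, $A\mapsto X_A$ is an equivalence from $\cF_n^\op$ onto the compact objects of $\Sp^{BPU(n)}$. In particular $X_A$ and its homotopy orbit spectrum $\bar X_A$ are finite spectra. For $A\in\cF_a$ and $B\in\cF_b$ the tensor product of morphisms identifies $X_{A\otimes B}$ with the spectrum induced from $X_A\wedge X_B$ along $PU(a)\times PU(b)\to PU(ab)$, as one checks on generators. In other words, $\otimes$ corresponds to Day convolution on $\mathcal B$.

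\subsection{Twisted K\"unneth theories}
The following definition allows for the noncommutativity of Morava $\K$-theory at the prime $2$.

\begin{defn}\label{kunneth}
A {\em K\"unneth theory} on a tensor triangulated category is a homological or cohomological functor $H$ to graded vector spaces over an evenly graded field, with natural, unital and associative isomorphisms $H(A)\otimes H(B)\cong H(A\otimes B)$, under which the symmetry becomes
$$x\otimes y\mapsto(-1)^{|x||y|}y\otimes x+v\,Qy\otimes Qx.$$
Here either the second term is absent, or the characteristic is $2$, $v$ is a scalar, and $Q$ is a natural derivation with $Q^2=0$.
\end{defn}

The Morava $\K$-theories are K\"unneth theories on spectra. If $E$ is a commutative ring spectrum with $\pi_*E=\ZZ[u^{\pm1}]$, then $\pi_*(-/p)$ is a K\"unneth theory on $E$-modules \cite{Wur,Str}.

The irreducible representations of a matrix algebra form a torsor over the groupoid $\CP$ of Hermitian lines. This defines the Dixmier--Douady class as a symmetric monoidal map $\delta:\mathcal B\to K(\ZZ,3)$. Its restriction to $BPU(n)$ is killed by $n$ and has fiber $BU(n)$. Set $T=\Sph[\CP]$, and let $[k]:T\to T$ be the ring map induced by the $k$-th power map. By Snaith's theorem \cite{Sna}, $KU=T[\beta^{-1}]$ for the Bott class $\beta\in\pi_2T$. As a $T$-module $KU$ is a local system $\cL$ on $K(\ZZ,3)$, which is a symmetric monoidal functor to $KU$-modules. For $k\in\ZZ$ and $A\in\cF_n$ we set
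$$KU^{(k)}(A)=\bigl(X_A\wedge(k\delta)^*\cL\bigr)_{hPU(n)}.$$
This is a perfect $KU$-module. Both $A\mapsto\bar X_A$ and $A\mapsto KU^{(k)}(A)$ are symmetric monoidal on $\bigoplus_n\cF_n$, since they are the colimit preserving extensions of symmetric monoidal functors on $\mathcal B$.

\begin{defn}
Let $\Omega_p=\{(p,1,j)\mid0\le j\le\infty\}\sqcup\{(p,h)\mid2\le h\le\infty\}$, topologized as two convergent sequences with their limits. Let $\Omega$ be the one-point compactification of $\coprod_p\Omega_p$, with the added point called $\QQ$. The {\em heights} of $\QQ$, $(p,1,j)$ and $(p,h)$ are $0$, $1$ and $h$. With the convention $p^\infty=0$ we set, for $A\in\cF_n$,
$$H_\QQ(A)=H_*(\bar X_A;\QQ),\quad H_{(p,1,j)}(A)=\pi_*\bigl(KU^{(p^j)}(A)/p\bigr),\quad H_{(p,h)}(A)=K(h)_*\bar X_A,$$
and $\sigma(A)=\{\kappa\in\Omega\mid H_\kappa(A)\ne0\}$.
\end{defn}

Each $H_\kappa$ is a K\"unneth theory on $\bigoplus_n\cF_n$ with finite dimensional values, and $H_\kappa(M_n)$ is an even line. Therefore $\sigma(M_n)=\Omega$ and $\sigma(A\otimes B)=\sigma(A)\cap\sigma(B)$.

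\begin{ex}
Let $P$ be a principal $PU(n)$-bundle over a finite complex $Y$, and let $A$ be the algebra of sections of the associated bundle of matrix algebras. Induction over the cells of $Y$ gives $X_A=\Sigma^\infty P_+$ and $\bar X_A=\Sigma^\infty Y_+$. Thus $KU^{(k)}(A)$ is the $\K$-homology of $Y$ twisted by $k$ times the Dixmier--Douady class of $A$.
\end{ex}

The next lemma explains why twists occur only at height one. Its first step is the unipotence argument for unitary groups of Mathew--Naumann--Noel \cite{MNN}.

\begin{lem}\label{unipotent}
Let $G=PU(n)$ and $X\in\Sp^{BG}$. Let $K$ be $H\QQ$, or $K(h)$ with $2\le h\le\infty$, or $K(1)$ at a prime $p\nmid n$.
\begin{enumerate}
\item If $K\wedge X_{hG}=0$, then $K\wedge X=0$.
\item If $K\wedge X\ne0$, then $K\wedge G_+\in\Loc(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
We claim that $K\wedge G_+\in\Loc(K)$, where $K$ carries the trivial action. Applying $(-\wedge X)_{hG}$ then gives (1). Applying $-\wedge X$ gives $K\wedge G_+\wedge X\in\Loc(X)$. This object is induced from the underlying spectrum of $K\wedge X$, which is a sum of shifts of $K$. This gives (2).

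For $K=H\QQ$ or $H\FF_p$ the claim follows from the finite Postnikov tower of $K\wedge G_+$, because $BG$ is simply connected. For the other cases we first work in $\Sp^{BSU(n)}$. On $BSU(i)$, $i\ge2$, there is a cofiber sequence $(SU(i)/SU(i-1))_+\to S^0\to S^{\CC^i}$, and $MU\wedge S^{\CC^i}$ is a constant local system by the Thom isomorphism. Inducing to $SU(n)$ we find
$$MU\wedge(SU(n)/SU(i-1))_+\in\thick\bigl(MU\wedge(SU(n)/SU(i))_+\bigr).$$
Hence $MU\wedge SU(n)_+\in\thick(MU)$. Now use the fiber sequence $BSU(n)\to BG\xrightarrow{w}B^2\mu_n$, and let $\mathcal R$ be the local system on $B^2\mu_n$ induced from $\Sph$ at the base point. Inducing to $G$ gives $MU\wedge G_+\in\thick(MU\wedge w^*\mathcal R)$. Since $K$ is a retract of $K\wedge MU$, it suffices to prove that $K\wedge\mathcal R\in\Loc(K)$ in $\Sp^{B^2\mu_n}$.

The fiber of $\mathcal R$ is $\Sph[B\mu_n]$, so $K\wedge\mathcal R\simeq K$ if $p\nmid n$. For $2\le h<\infty$ we use Theorem B(1) of \cite{BCSY}, which extends a theorem of Hopkins--Lurie. Let $Y$ be a $\pi$-finite space such that $\pi_1Y$ is a $p$-group and $\pi_{h+1}Y$ has order prime to $p$. The theorem says that global sections identify $T(h)$-local systems on $Y$ with $T(h)$-local modules over the cochain algebra, where $T(h)$ is a telescope of height $h$. In particular the constant local system generates them. This applies to $Y=B^2\mu_n$. The functor $K(h)\wedge-$ from $T(h)$-local spectra to spectra preserves colimits, and the claim follows.
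\end{proof}

\begin{lem}\label{supports}
Let $A\in\cF_n$.
\begin{enumerate}
\item For $r\ne0$ there is a natural equivalence of spectra $KU^{(k)}(A)[1/r]\simeq KU^{(rk)}(A)[1/r]$. Whether $KU^{(k)}(A)/p$ vanishes depends only on $\min(\nu_p(k),\nu_p(n))$.
\item Let $\kappa\in\Omega_p$ and $H_\kappa(A)=0$. Then $H_{\kappa'}(A)=0$ for $\kappa'=\QQ$ and for all $\kappa'\in\Omega_p$ of smaller height than $\kappa$.
\item The set $\sigma(A)$ is open and closed in $\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $[r]$ is an automorphism of $T[1/r]$ and sends $\beta$ to $r\beta$. It therefore induces an equivalence $\cL[1/r]\simeq r^*\cL[1/r]$. For the second assertion take $r$ prime to $p$ and use $n\delta=0$.

(2) Let $\kappa=(p,h)$. Then $K(h)\wedge X_A=0$ by Lemma \ref{unipotent}. A finite $K(h)$-acyclic spectrum is $K(h')$-acyclic for all $h'<h$ (see Theorem 2.11 of \cite{Rav84}). So $K(h')\wedge X_A$ and $X_A\wedge(k\delta)^*\cL/p$ vanish, and so do their homotopy orbits. Next, if $KU^{(k)}(A)/p=0$, then the finitely generated groups $\pi_iKU^{(k)}(A)$ are finite. By (1) with $r=n$ the spectrum $KU\wedge\bar X_A$ is rationally trivial, so $H_\QQ(A)=0$.

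(3) For large $h$ the Atiyah--Hirzebruch spectral sequence for $K(h)_*\bar X_A$ collapses, so $(p,h)\in\sigma(A)$ if and only if $(p,\infty)\in\sigma(A)$. The limit point $(p,1,\infty)$ is covered by (1). If $\QQ\in\sigma(A)$, then $\sigma(A)=\Omega$ by (2). Otherwise $H_*(\bar X_A;\FF_p)=0$ for almost all $p$, and for these $p$ we have $\sigma(A)\cap\Omega_p=\emptyset$ by (2).
\end{proof}

\subsection{Thick subcategories after amplification}
Fix $n$. Let $G_\infty=\colim_rPU(n^r)$, formed along $g\mapsto g\otimes1$, and let $R=\Sph[G_\infty]$. Since perfect modules commute with filtered colimits of ring spectra,
\begin{equation}\label{limit}
\Perf(R)^\op\simeq\colim\bigl(\cF_n\xrightarrow{\otimes M_n}\cF_{n^2}\xrightarrow{\otimes M_n}\cdots\bigr).
\end{equation}
We write $\tilde X_A$ for the $R$-module induced from $X_A$. The class $\delta$ gives a ring map $R\to T$. Up to the sign of $k$, which is immaterial by Lemma \ref{supports}, $KU^{(k)}(A)$ is the base change of $\tilde X_A$ along $R\to T\xrightarrow{[k]}T\to KU$.

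Suppose that $p\mid n$. The fiber of $G_\infty\to\CP$ is $\colim_rU(n^r)$. The maps $g\mapsto g\otimes1$ induce multiplication by $n$ on stable homotopy groups of unitary groups, so this fiber is a connected $H$-space whose homotopy groups are $\ZZ[1/n]$-modules. Hence {\em $R\to T$ is an equivalence modulo $p$}.

Give $KU/p$ the structure of an associative $KU$-algebra and set $\Lambda=KU/p\wedge R\simeq KU/p\wedge T$. The ring $KU_0(\CP)$ is the ring of integer valued polynomials, where evaluation at $k$ is induced by $T\xrightarrow{[k]}T\to KU$ \cite{AHS}. By Mahler's theorem its reduction modulo $p$ is the ring $\cO$ of locally constant functions $\ZZ_p\to\FF_p$. Thus
$$\pi_*\Lambda=\cO[u^{\pm1}].$$
The ring $\cO$ is a filtered union of finite products of fields. So it is coherent, and every finitely presented module is a finite sum of modules $\cO e$ with $e$ idempotent. It follows that every perfect $\Lambda$-module is a finite sum of shifts of modules $\Lambda e$. We call the union of the supports of these idempotents its {\em support}. It is open and closed in $\ZZ_p$, and an inclusion of supports implies an inclusion of the thick subcategories generated. By Lemma \ref{supports}(1), for every $k\in\ZZ$,
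\begin{equation}\label{padic}
k\text{ lies in the support of }KU/p\wedge\tilde X_A\iff(p,1,\nu_p(k))\in\sigma(A).
\end{equation}

\begin{thm}\label{homog}
Let $A,B\in\cF_n$. Then $\sigma(B)\subseteq\sigma(A)$ if and only if $B\otimes M_{n^r}\in\thick(A\otimes M_{n^r})$ for some $r$.
\end{thm}

\begin{proof}
The second condition implies the first because each $H_\kappa$ is exact and $\sigma(M_{n^r})=\Omega$. Assume that $\sigma(B)\subseteq\sigma(A)$. We first show that
\begin{equation}\label{fieldwise}
K\wedge\tilde X_B\in\Loc(\tilde X_A)
\end{equation}
for $K=H\QQ$ and for $K=K(h)$, $1\le h\le\infty$, at every prime $p$.

Let $K$ be as in Lemma \ref{unipotent}. If $K\wedge X_A\ne0$, then $K\wedge X_B\in\Loc(X_A)$ by part (2) of that lemma. If $K\wedge X_A=0$, then $K\wedge\bar X_A=0$, hence $K\wedge\bar X_B=0$ by assumption, and $K\wedge X_B=0$ by part (1). In both cases \eqref{fieldwise} follows by induction to $R$. There remains $K=K(1)$ with $p\mid n$. As $\ZZ$ is dense in $\ZZ_p$, it follows from \eqref{padic} that the support of $KU/p\wedge\tilde X_B$ is contained in that of $KU/p\wedge\tilde X_A$. So the former module lies in the thick subcategory generated by the latter, which proves \eqref{fieldwise}.

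Let $L$ be the localization of $R$-modules with kernel $\Loc(\tilde X_A)$. It preserves colimits because $\tilde X_A$ is compact. Consider the ring spectrum
$$E=\End_R(L\tilde X_B)\simeq\map_R(\tilde X_B,L\tilde X_B).$$
By compactness of $\tilde X_B$ and \eqref{fieldwise} we have $K\wedge E\simeq\map_R(\tilde X_B,L(K\wedge\tilde X_B))=0$ for all the above $K$. A ring spectrum with this property is zero by the nilpotence theorem (see Theorem 3 of \cite{HS}). Hence $\tilde X_B\in\Loc(\tilde X_A)$, and then $\tilde X_B\in\thick(\tilde X_A)$ by compactness \cite{Nee}. This relation holds at some finite stage of \eqref{limit}.
\end{proof}

In particular, $A\otimes M_{n^r}$ and $B\otimes M_{n^r}$ generate the same bootstrap category in $\pNSp$ for large $r$ if and only if $\sigma(A)=\sigma(B)$. We now show that none of the twists is redundant.

\begin{prop}\label{realize}
Let $j,j'\in\{0,1,\dots,\infty\}$ be distinct. There are $r\ge1$ and $A\in\cF_{p^r}$ such that $(p,1,j)\notin\sigma(A)$ and $(p,1,j')\in\sigma(A)$.
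\end{prop}

\begin{proof}
Take $n=p$ above. Consider the map of commutative ring spectra $T\to T[\beta^{-1}]\times T$ whose components are the localization and $[p]$ (compare \cite{Wes}). The image of $\beta$ in $\cO[u^{\pm1}]$ is $u$ times the function $k\mapsto k$. So on $\cO$ this map is $\phi\mapsto(\phi|_{\ZZ_p^\times},\phi(p\,\cdot))$, which is bijective. Hence
$$L_{K(1)}T\simeq L_{K(1)}KU\times L_{K(1)}T.$$
Define idempotents of $\pi_0L_{K(1)}T=\pi_0L_{K(1)}R$ by $e_0=(1,0)$ and $e_{i+1}=(0,e_i)$. The image of $e_i$ in $\cO$ is the indicator function of $p^i\ZZ_p^\times$. Put $e=e_j$ if $j<\infty$, and $e=1-e_{j'}$ otherwise. Then $e(p^j)=1$ and $e(p^{j'})=0$.

Let $W=R\wedge\Sph/p$ and let $v:\Sigma^d\Sph/p\to\Sph/p$ be an Adams map. The telescope theorem of Mahowald and Miller at height one gives $L_{K(1)}R\wedge\Sph/p\simeq W[v^{-1}]$ (see Section 4 of \cite{Bou}). The element $e$ therefore defines an $R$-linear map $W\to W[v^{-1}]$. As $W$ is compact, it factors through a map $g:W\to\Sigma^{-md}W$ for some $m$. After smashing with $KU/p$ the map $v$ is invertible, and $g$ becomes multiplication by $e$ on $\Lambda\oplus\Sigma\Lambda$. So the support of $KU/p\wedge\mathrm{cone}(g)$ is the zero set of $e$. By \eqref{limit} the cone of $g$ is $\tilde X_A$ for some $A\in\cF_{p^r}$, and \eqref{padic} finishes the proof.
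\end{proof}

\section{The thick subcategory theorem}\label{primes}
\begin{defn}
For $S\subseteq\Pi$, $\kappa\in\Omega$ and $A\in\cF$ we set
$$H_{S,\kappa}(A)=\bigoplus_{n\in\NN_S}H_\kappa(\gr_nA),\qquad\cP(S,\kappa)=\{A\in\cF\mid H_{S,\kappa}(A)=0\}.$$
\end{defn}

A product $ab$ lies in $\NN_S$ if and only if both $a$ and $b$ do. By Lemma \ref{grtensor} the functor $H_{S,\kappa}$ is therefore a K\"unneth theory on $\cF$, and $\cP(S,\kappa)$ is a prime. It does not contain $C$, since $\gr_1C=\Sigma\CC$.

\begin{thm}\label{main}
The primes of $\cF$ are the ideals $\cP(S,\kappa)$, for $S\subseteq\Pi$ and $\kappa\in\Omega$, and the ideals $\cQ(\fp)$, for $\fp$ a homogeneous prime of $\ZZ[u]$. For $A,B\in\cF$, some tensor power of $B$ lies in $\langle A\rangle$ if and only if \eqref{criterion} holds.
\end{thm}

\begin{proof}
Give $2^\Pi\times\Omega$ the product topology, which is compact. For $A\in\cF$ the set
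$$s(A)=\{(S,\kappa)\mid A\notin\cP(S,\kappa)\}=\bigcup_n\,\{S\mid n\in\NN_S\}\times\sigma(\gr_nA)$$
is open and closed by Lemma \ref{supports}(3). We have $s(A\oplus A')=s(A)\cup s(A')$ and $s(A\otimes A')=s(A)\cap s(A')$. Taking for $S$ the set of prime factors of $n$, one sees that $s(B)\subseteq s(A)$ is equivalent to the second condition in \eqref{criterion}.

By Proposition \ref{connective} we need only consider a prime $\cP$ with $C\notin\cP$. We claim that
\begin{equation}\label{claim}
A\in\cP\ \text{ and }\ s(B)\subseteq s(A)\quad\Longrightarrow\quad B\in\cP.
\end{equation}
Fix $n$. Choose $N\ge1$ such that every $m\mid n^\infty$ with $\gr_mA\ne0$ divides $n^N$, and form the objects
$$A'=\bigoplus_{m\mid n^N}\gr_mA\otimes M_{n^N/m},\qquad B'=(\gr_nB)^{\otimes N}$$
of $\cF_{n^N}$. Then $A'\in\cP$ by Corollary \ref{layers}, and $\sigma(B')\subseteq\sigma(A')$. By Theorem \ref{homog} we have $B'\otimes M_n^{\otimes r}\in\cP$ for some $r$. Hence $\gr_nB\in\cP$ or $M_n\in\cP$. In the second case we also have $\gr_nB\in\thick(M_n)\subseteq\cP$. So all layers of $B$ lie in $\cP$, which proves \eqref{claim}.

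By \eqref{claim} the closed sets $s(B)\setminus s(A)$, with $A\in\cP$ and $B\notin\cP$, are nonempty. They are stable under finite intersections, because
$$\bigl(s(B)\setminus s(A)\bigr)\cap\bigl(s(B')\setminus s(A')\bigr)=s(B\otimes B')\setminus s(A\oplus A').$$
By compactness they have a common point $(S,\kappa)$. Taking $B=\CC$ gives $\cP\subseteq\cP(S,\kappa)$, and taking $A=0$ gives the reverse inclusion. This proves the first assertion. The second follows, since \eqref{criterion} now says that every prime containing $A$ contains $B$.
\end{proof}

\begin{ex}
The dimension drop algebra $Z_{2,3}$ is the homotopy pullback of the unital embeddings $M_2\to M_6\leftarrow M_3$. Its layers are $M_2$, $M_3$ and $\Sigma^{-1}M_6$, and $k_*(Z_{2,3})=\ZZ[u]$. Hence $\langle Z_{2,3}\rangle$ contains a tensor power of $M_n$ if and only if $n$ is divisible by $2$ or by $3$.
\end{ex}

\begin{rem}
The tensor power in Theorem \ref{main} cannot be omitted. The functor $\gr_2$ vanishes on $\langle M_4\rangle$, so this ideal contains $M_2\otimes M_2$ but not $M_2$. We do not classify the ideals that are not radical.
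\end{rem}

\subsection{The topology of the Balmer spectrum}
Set $\kappa_{(0)}=\kappa_{(u)}=\QQ$, $\kappa_{(p)}=(p,1,0)$ and $\kappa_{(p,u)}=(p,\infty)$. The inclusions between the primes $\cQ(\fp)$ were given in Proposition \ref{connective}, and no $\cQ(\fp)$ is contained in a $\cP(S,\kappa)$ because $C\in\cQ(\fp)$. The remaining inclusions are as follows.

\begin{thm}\label{order}
\begin{enumerate}
\item We have $\cP(S,\kappa)\subseteq\cP(S',\kappa')$ if and only if $S'\subseteq S$ and one of the following holds:
\begin{enumerate}
\item $\kappa'=\kappa$ or $\kappa'=\QQ$;
\item $\kappa,\kappa'\in\Omega_p$ for some $p$, and $\kappa'$ has smaller height than $\kappa$;
\item $\kappa,\kappa'\in\Omega_p$ for some $p\notin S'$, and both have height one.
\end{enumerate}
\item We have $\cP(S,\kappa)\subseteq\cQ(\fp)$ if and only if $\cP(S,\kappa)\subseteq\cP(\Pi,\kappa_\fp)$.
\end{enumerate}
In particular, the only repetition in Theorem \ref{main} is that $\cP(S,(p,1,j))$ does not depend on $j$ when $p\notin S$.
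\end{thm}

\begin{proof}
(1) The conditions are sufficient by Lemma \ref{supports}. Conversely, assume the inclusion. For a prime number $\ell$ we have $M_\ell\in\cP(S,\kappa)$ if and only if $\ell\notin S$, so $S'\subseteq S$. Next restrict to $\cF_1$, which is the opposite of the category of finite spectra. Finite spectra of every type exist at every prime \cite{Mit}. Hence either $\kappa'=\QQ$, or $\kappa$ and $\kappa'$ lie in the same $\Omega_p$ and the height of $\kappa'$ is at most that of $\kappa$. If both heights are one and $p\in S'$, then $\kappa=\kappa'$ by Proposition \ref{realize}.

(2) By Lemma \ref{grtensor} the objects all of whose layers lie in $\cQ(\fp)$ form a prime $\cP'\subseteq\cQ(\fp)$. By Corollary \ref{layers} it contains every $\cP(S,\kappa)$ that is contained in $\cQ(\fp)$. It contains neither $C$ nor any $M_n$, so $\cP'=\cP(\Pi,\kappa')$ for some $\kappa'$ by Theorem \ref{main}. On $\cF_1$ the functor $k_*$ is ordinary connective $\K$-theory. This shows that $\kappa'=\kappa_\fp$, except that for $\fp=(p)$ it only gives $\kappa'=(p,1,j)$ for some $j$.

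Now $k_*(A)[u^{-1}]$ is the operator $\K$-theory of $A$, since the natural map is an isomorphism for matrix algebras. So $\cQ((p))$ consists of the objects whose mod $p$ operator $\K$-theory, or equivalently $\K$-homology, vanishes. On $\cF_n$ operator $\K$-homology is $KU^{(\pm1)}$, by the agreement of the analytic and homotopical definitions of twisted $\K$-theory \cite{Ros,AGG}. Hence $j=0$.
\end{proof}

\begin{rem}
These results determine $\Spc\cF$ as a topological space. In the constructible topology it is the disjoint union of the homogeneous spectrum of $\ZZ[u]$, with its constructible topology, and the set of all $\cP(S,\kappa)$. The latter carries the quotient topology from the compact space $2^\Pi\times\Omega$, because the sets $s(A)$ are open and closed. As in any Balmer spectrum, a subset is closed if and only if it is closed in the constructible topology and stable under passing to smaller primes. By Theorem 4.10 of \cite{Bal} the radical ideals of $\cF$ correspond bijectively to the unions of closed subsets with quasi-compact complement.
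\end{rem}

\section{The nilpotence theorem}\label{nilp}
By Proposition \ref{connective} the category $\cF/\langle C\rangle$ embeds monoidally in the perfect modules over a commutative ring spectrum $\mathbf k$ with $\pi_*\mathbf k=\ZZ[u]$. Base change to $\mathbf k[u^{-1}]\otimes\QQ$, $H\QQ$, $\mathbf k[u^{-1}]/p$ and $H\FF_p$ gives K\"unneth theories $H_\fp$ for $\fp=(0)$, $(u)$, $(p)$ and $(p,u)$. The kernel of $H_\fp$ is a prime containing $C$, and testing on the cones of homogeneous elements of $\ZZ[u]$ shows that it is $\cQ(\fp)$. By Theorem \ref{main}, {\em every prime of $\cF$ is thus the kernel of a K\"unneth theory with finite dimensional values, which takes each $M_n$ to zero or to an even line}.

To pass from objects to morphisms we use J.~Smith's idempotents (see Appendix C of \cite{Rav92}). We write $a|b$ for the dimension of a graded vector space with $a$ even and $b$ odd generators.

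\begin{lem}\label{smith}
Let $H$ be a K\"unneth theory of characteristic $p$ or $0$. Let $H(X)$ and $H(Y)$ have dimensions $a|b$ and $(a+1)|b$. Then for some $k\ge1$ there is an idempotent $e\in\ZZ_{(p)}[\Sigma_k]$ that is zero on $H(X^{\otimes k})$ and nonzero on $H(Y^{\otimes k})$.
\end{lem}

\begin{proof}
Put $m=a+1+\lfloor b/(p-1)\rfloor$, and let $\lambda$ be the partition with rows $\lambda_i=(p-1)(m+1-i)$, $1\le i\le m$. Let $k$ be its size. The box in row $i$ and column $(p-1)c+r$, where $1\le r\le p-1$, has hook length $p(m+1-i-c)-r$. This is prime to $p$. So the Young symmetrizer of $\lambda$, divided by the product of the hook lengths, is an idempotent $e\in\ZZ_{(p)}[\Sigma_k]$.

For the usual signed action of $\Sigma_k$ on the $k$-th tensor power of a space of dimension $a|b$, the rank of $e$ is the same as in characteristic zero, since the action lifts to $\ZZ_{(p)}$. By the hook theorem \cite{BR} this rank is zero if and only if $\lambda_{a+1}>b$. Our choice of $m$ gives $\lambda_{a+1}>b\ge\lambda_{a+2}$, as required. If the term with $Q$ is present in Definition \ref{kunneth}, filter $H(X)$ and $H(Y)$ by the kernel of $Q$. The action of $\Sigma_k$ preserves the induced filtration on the tensor power and is the usual action on the associated graded space. So the ranks of $e$ are unchanged.
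\end{proof}

\begin{thm}\label{nilpotence}
A morphism $f:A\to B$ in $\cF$ satisfies $f^{\otimes N}=0$ for some $N$ if and only if $H_{S,\kappa}(f)=0$ for all $S,\kappa$ and $H_\fp(f)=0$ for all $\fp$.
\end{thm}

\begin{proof}
The condition is necessary by the K\"unneth isomorphisms. Assume that it holds.

{\em Step 1: for every prime $\cP$ there are $W\notin\cP$ and $k$ such that $f^{\otimes k}\otimes W$ factors through an object of $\cP$.} Let $H$ be the theory with kernel $\cP$, and let $\cK$ be the idempotent completion of $\cF/\cP$. For $U\in\cK$ the object $U\oplus\Sigma U$ comes from $\cF$. So $H$ extends to a K\"unneth theory on $\cK$ that detects zero objects. In particular, the integers that are nonzero in its field act invertibly on $\cK$.

The objects $A$ and $B$ are built from finitely many matrix algebras. Let $M$ be the tensor product of those that are not in $\cP$. Permutations of the factors of a tensor power of $M$ are inner, hence homotopic to the identity. By Voevodsky's criterion (see Section 2.2 of \cite{Rob}) the colimit of $\cK$ along $-\otimes M$ is therefore a symmetric monoidal stable $\infty$-category in which $M$ is invertible. There each of our finitely many matrix algebras is zero or invertible, so $A$ is dualizable. We realize the duality at a finite stage of the colimit. After replacing $M$ by a tensor power, we obtain $D\in\cK$ and morphisms
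$$\eta:M\to D\otimes A,\qquad\epsilon:A\otimes D\to M$$
such that $(\epsilon\otimes A)(A\otimes\eta)$ is the symmetry $A\otimes M\to M\otimes A$. Put $Z=D\otimes B$ and $g=(D\otimes f)\eta:M\to Z$. Then $H(g)=0$, and $M\otimes f$ factors through $A\otimes g$.

Choose an exact triangle $X\xrightarrow{q}Y\xrightarrow{i}M\xrightarrow{g}Z$. Since $H(g)=0$, the space $H(Y)$ is the sum of $H(X)$ and an even line. Take $k$ and $e$ from Lemma \ref{smith}. Then $e$ is zero on $X^{\otimes k}$, whereas its image $Y_0$ on $Y^{\otimes k}$ is nonzero. The flip on $M\otimes M$ is the identity and $gi=0$, so $g\otimes i=0$. Hence $g\otimes Y$ factors through $Z\otimes q$, and $g^{\otimes k}\otimes Y^{\otimes k}$ factors through $Z^{\otimes k}\otimes q^{\otimes k}$. As $e\,q^{\otimes k}=q^{\otimes k}e=0$, we get $g^{\otimes k}\otimes Y_0=0$. It follows that $f^{\otimes k}\otimes W_0=0$ for the nonzero object $W_0=M^{\otimes k}\otimes Y_0$. Any $W\in\cF$ representing $W_0\oplus\Sigma W_0$ has the required property.

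{\em Step 2.} Let $\cN$ consist of the objects $U\in\cF$ with $f^{\otimes N}\otimes U=0$ for some $N$. It is an ideal. Indeed, if $U'\to U\to U''$ is a cofiber sequence with $f^{\otimes a}\otimes U'=0$ and $f^{\otimes b}\otimes U''=0$, then $f^{\otimes b}\otimes U$ factors through $B^{\otimes b}\otimes U'$, so that $f^{\otimes(a+b)}\otimes U=0$.

Suppose that $\CC\notin\cN$. Recall that an ideal disjoint from a tensor multiplicative family of objects is contained in a prime disjoint from that family (see Lemma 2.2 of \cite{Bal}). By this and Zorn's lemma there is a prime $\cP$ that is minimal among those containing $\cN$. By Step 1 there are $W\notin\cP$ and $U\in\cP$ such that $f^{\otimes k}\otimes W$ factors through $U$. The family of objects $U^{\otimes m}\otimes W'$, with $m\ge0$ and $W'\notin\cP$, meets $\cN$, since otherwise there would be a smaller prime containing $\cN$. Choose $U^{\otimes m}\otimes W'\in\cN$. The morphism $f^{\otimes km}\otimes W^{\otimes m}\otimes W'$ factors through this object, so it vanishes after tensoring with a further power of $f$. Thus $W^{\otimes m}\otimes W'\in\cN\subseteq\cP$, which is impossible. Hence $\CC\in\cN$.
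\end{proof}

For $k=l=1$ the following is Nishida's theorem.

\begin{cor}
An element $f\in\pi_i\map(M_k,M_l)$ is tensor nilpotent if and only if its image in $k_i(\CC)\subseteq\ZZ[u]$ is zero.
\end{cor}

\begin{proof}
The condition is necessary because $\ZZ[u]$ is a domain. If it holds, then $H_\fp(f)=0$ for all $\fp$. If $k\ne l$, then $\gr_nf=0$ for all $n$, and we are done. If $k=l$ and $i\le0$, then $f=0$ by \eqref{directed}. Let $k=l$ and $i>0$. On homotopy orbits $f$ induces an element of $\pi_i\Sph$, which is zero in all Morava $\K$-theories, in rational homology and in $KU$. By Lemma \ref{supports}(1) each element $KU^{(m)}(f)\in\pi_iKU$ vanishes after inverting $k$, so it is zero. Thus $H_{S,\kappa}(f)=0$ for all $S$ and $\kappa$.
\end{proof}

\section{K\"unneth theories on the Kasparov category}\label{kasparov}
On the Rosenberg--Schochet bootstrap category, $\K$-theory with coefficients in $\QQ$ or $\FF_p$ is a K\"unneth theory, and these theories give all primes of its compact part \cite{Del}. One might hope to repair the failure of the K\"unneth formula on the whole of $\KKcat$ by changing the theory. We show that this is impossible. The group, the extension and the projection used below are those of Skandalis \cite{Ska}. The additional point is that the class of the extension vanishes, which produces a $\K$-homology class detecting the projection.

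\begin{prop}\label{anomaly}
Let $\otimes$ be either the maximal or the minimal tensor product. There are a separable $C^*$-algebra $A$, a flip invariant class $x\in\KK(\CC,A\otimes A)$ and a class $y\in\KK(A\otimes A,\CC)$ such that
$$y\circ x=1\in\ZZ,\qquad(y\otimes\id_A)\circ(\id_A\otimes x)=0\in\KK(A,A).$$
\end{prop}

\begin{proof}
Let $G$ be a torsion free cocompact lattice in $Sp(2,1)$. It is hyperbolic and residually finite, it has property (T), and its nontrivial conjugacy classes are infinite. Take $A=C_r^*(G)$ for the maximal tensor product and $A=C^*(G)$ for the minimal one. Put $\Gamma=G\times G$, and let $\lambda$ and $\rho$ be the left and right regular representations of $G$.

{\em The extension.} The boundary $\partial G$ is the quotient of $Sp(2,1)$ by a connected amenable subgroup, and $N=C(\partial G)\rtimes G$ is nuclear. Extend functions on $\partial G$ continuously to $G\cup\partial G$ and let them act on $\ell^2G$ by multiplication. Together with $\lambda$ this maps $N$ to the Calkin algebra. Conjugation by the inversion of $G$ gives a second such map. The two maps commute, because right translations act trivially on the boundary. We obtain Emerson's extension of $N\otimes N=C(\partial G\times\partial G)\rtimes\Gamma$ by the compact operators \cite{Eme}. It is semisplit by nuclearity, so it has a class $\Delta\in\KK^1(N\otimes N,\CC)$. Its pullback along the inclusion $\iota:C^*_r(\Gamma)\to N\otimes N$ is a semisplit extension
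$$0\to\cpt\to\cE\to C_r^*(\Gamma)\to0,\qquad\cE\subseteq B(\ell^2G)\oplus C^*_r(\Gamma),$$
with class $\Delta\circ\iota$. The formula
$$\mu(u_g\otimes u_h)=(\lambda_g\rho_h,u_{(g,h)})$$
defines a $*$-homomorphism $\mu:A\otimes A\to\cE$. For the minimal tensor product this is the factorization property of residually finite groups (see Section 6.4 of \cite{BO}). The same formula shows that the extension splits after pullback along $\pi:C^*(\Gamma)\to C^*_r(\Gamma)$. Thus $\Delta\circ\iota\circ\pi=0$.

{\em Its class is zero.} We use Kasparov's element $\gamma\in\KK^\Gamma(\CC,\CC)$ (see Section 5 of \cite{Kas}). It factors through a proper commutative $\Gamma$-algebra. The full and reduced crossed products of that algebra agree, so the reduced descent $j_r(\gamma)$ factors through $\pi$. Moreover, $\gamma$ is the restriction of an element for $Sp(2,1)\times Sp(2,1)$ that equals $1$ on closed connected amenable subgroups. So $\gamma$ acts as the identity on $C(\partial G\times\partial G)$, which gives $\iota\circ j_r(\gamma)=\iota$. Therefore
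$$\Delta\circ\iota=\Delta\circ\iota\circ j_r(\gamma)=0.$$
By the six term exact sequence there is $y_0\in\KK(\cE,\CC)$ that takes the value $1$ on the rank one projections of $\cpt$. Put $y=y_0\circ\mu$.

{\em The two identities.} Let $z\in A\otimes A$ be the image of the Kazhdan projection of $G$ under $g\mapsto u_g\otimes u_g$, and put $x=[z]$. This class is flip invariant. The invariant vectors of $g\mapsto\lambda_g\rho_g$ are the multiples of $\delta_1$, and $\lambda\otimes\lambda$ has none. So $\mu(z)$ is a rank one projection in $\cpt$, and $y\circ x=1$.

Finally, represent $y_0$ by a Fredholm module on a Hilbert space $\mathcal H$. Then $y_0\otimes\id_A$ is represented on the Hilbert module $\mathcal H\otimes A$, so it factors through $\cE\otimes_{\min}A$. The image of $1\otimes z$ in $\cE\otimes_{\min}A$ is the Kazhdan projection of the representation $g\mapsto\mu(1\otimes u_g)\otimes u_g$. On $\ell^2G\oplus\ell^2\Gamma$ the first tensor factor is a multiple of the regular representation. By Fell's absorption principle so is the tensor product, and the projection vanishes. So the $*$-homomorphism $a\mapsto a\otimes z$, which represents $\id_A\otimes x$, becomes zero in $\cE\otimes_{\min}A$.
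\end{proof}

\begin{thm}\label{nokunneth}
There is no K\"unneth theory on $\KKcat$, for either the maximal or the minimal tensor product. No assumption of continuity or of finite dimensionality is needed.
\end{thm}

\begin{proof}
Let $H$ be a covariant K\"unneth theory and take $A,x,y$ from Proposition \ref{anomaly}. Put $V=H(A)$, $t=H(x)(1)\in V\otimes V$ and $\phi=H(y)$, so that $\phi(t)=1$. Write $t=\sum a_i\otimes b_i$ with homogeneous terms and linearly independent $b_i$. The second identity in Proposition \ref{anomaly} says that $\sum\phi(w\otimes a_i)b_i=0$ for all $w\in V$. Hence $\phi(V\otimes a_i)=0$ for all $i$.

The tensor $t$ is invariant under the symmetry. If the term with $Q$ is present, then $(Q\otimes1)t=(1\otimes Q)t$ because $Q$ is a natural derivation, and hence $(Q\otimes Q)t=0$. So in every case $t=\sum\pm b_i\otimes a_i$. This gives $\phi(t)=0$, a contradiction.

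For a contravariant theory write $H(y)(1)=\sum a_i\otimes b_i$ with linearly independent $a_i$, and put $\psi=H(x)$. As before, $\psi(b_i\otimes V)=0$ and $\psi$ is graded symmetric. This contradicts $\sum\psi(a_i\otimes b_i)=1$.
\end{proof}

In particular there is no symmetric monoidal exact functor from $\KKcat$ to the category $D(\ZZ[u,u^{-1}])$ that describes the bootstrap category in Theorem 3.4 of \cite{Mah}. Nor can one remove the algebras with trivial $\K$-theory by a monoidal localization, as the last result shows.

\begin{cor}
There is a separable $C^*$-algebra $A_0$ with $\K_*(A_0)=0$ such that $\CC$ is a direct summand of $A_0\otimes_{\max}A_0$ in $\KKcat$. Hence the algebras with trivial $\K$-theory generate $\KKcat$ as an ideal.
\end{cor}

\begin{proof}
Let $A=C^*_r(G)$, $x$ and $y$ be as above, and let $\gamma_G$ be Kasparov's element for $G$. The idempotent $e=j_r(\gamma_G)\in\KK(A,A)$ factors through a nuclear algebra. Hence $e\otimes\id_A$ and $\id_A\otimes e$ factor through $A\otimes_{\max}A\to A\otimes_{\min}A$, which kills $x$. So $x=((1-e)\otimes(1-e))\circ x$. Idempotents split in $\KKcat$, since it has countable coproducts. Let $A_0$ be the image of $1-e$. Then $y\circ x=1$ factors through $A_0\otimes_{\max}A_0$. By Lafforgue's theorem \cite{Laf} the group $G$ satisfies the Baum--Connes conjecture, so $e$ is the identity on $\K_*(A)$ and $\K_*(A_0)=0$.
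\end{proof}

\end{document}
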